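\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Symp}{Symp}

\title{Symplectic invariance of pluricanonical curves on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article shows that every symplectomorphism between K\"ahler surfaces with ample canonical bundle is Hamiltonian isotopic to one that matches two given smooth $m$-canonical curves, for every $m\ge4$, and for every $m\ge1$ when $K^2\ge5$. For the canonical polarization, this replaces the large degree in the Donaldson--Auroux uniqueness theorem, which depends on the symplectomorphism, by a universal constant. In the same degrees, every Lagrangian sphere can be moved off the curve.
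\end{abstract}

\section{Introduction}

Donaldson \cite{Don} represented the large multiples of an integral symplectic class by symplectic hypersurfaces, and Auroux \cite{Aur97} proved that these hypersurfaces are unique up to isotopy once the multiple is large enough. As a consequence, a symplectomorphism between two polarized complex surfaces that respects the polarizations takes smooth curves in the $m$-th multiple of one polarization to such curves for the other, up to isotopy, for all $m\ge m_0$. The number $m_0$ comes from estimates on a path of almost complex structures, so it depends on the symplectomorphism. The theorem therefore says nothing about any particular degree. This difficulty is discussed, for Lefschetz pencils, in the introduction of \cite{Aur06}. The present article removes it for pluricanonical curves.

Let $X$ be a compact complex surface whose canonical bundle is ample, and let $\omega$ be a K\"ahler form on $X$, in any cohomology class. The letter $K$ stands for the canonical bundle, for its Chern class, and for the dual class in $H_2(X;\mathbb Z)$. An $m$-canonical curve is a member of $|mK|$.

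\begin{Definition}
A positive integer $m$ is called allowed for $X$ if $m=1$ or $(m-1)^2K^2\ge5$.
\end{Definition}

Every $m\ge4$ is allowed, and if $K^2\ge5$ then every $m$ is allowed. The main result is as follows.

\begin{Theorem}\label{thm:main}
Let $(X_0,\omega_0)$ and $(X_1,\omega_1)$ be compact K\"ahler surfaces with ample canonical bundles, and let $\varphi:X_0\to X_1$ be a symplectomorphism. Let $m$ be allowed, and let $D_i\subset X_i$ be smooth $m$-canonical curves. Then there is a Hamiltonian diffeomorphism $\psi$ of $X_1$ such that $\psi\varphi(D_0)=D_1$.
\end{Theorem}

No assumption is made on the canonical system when $m>1$. It may be empty, and all of its members may be reducible or non-reduced.

\begin{Corollary}
Let $D\subset X$ be a smooth $m$-canonical curve with $m$ allowed. Then the affine surface $(X\setminus D,\omega)$ is determined up to symplectomorphism by $m$ and the symplectic manifold $(X,\omega)$. Every component of $\Symp(X,\omega)$ contains a map that preserves $D$. \qed
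\end{Corollary}

Auroux, Gayet and Mohsen \cite{AGM} constructed Donaldson hypersurfaces that avoid a given Lagrangian, in a degree depending on the Lagrangian. For spheres this dependence can also be removed.

\begin{Theorem}\label{thm:sphere}
Let $D\subset X$ be a smooth $m$-canonical curve with $m$ allowed. Then every Lagrangian sphere in $(X,\omega)$ is Hamiltonian isotopic to a sphere in $X\setminus D$.
\end{Theorem}

The proofs count the embedded curves of Taubes \cite{Tau96,Tau00} modulo $2$, separately in each symplectic isotopy class. When $p_g=0$ the count singles out the algebraic $m$-canonical curves. When $p_g>0$ the count is made in the class $K$, where the curves that are counted need not be algebraic and may collapse to a non-reduced divisor. The main step shows that the $m$-fold cable of such a curve is nevertheless isotopic to an algebraic curve.

Several ingredients come from earlier work. Producing isotopies from paths of almost complex structures is Gromov's method; see \cite{ST} for its development in rational surfaces. Curve counts that remember more than homology appear in \cite{McD,SW}. The case $m=1$ rests on the localization lemma of Lee and Parker \cite{LP}. Li and Wu \cite{LW} used neck stretching to find symplectic representatives of a homology class that meet a Lagrangian sphere minimally, and lemma \ref{lem:avoid} follows their method while keeping track of the isotopy class. Cabling is related to the degree doubling of \cite{AK}.

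The results here concern curves only. It would be useful to know whether pluricanonical Lefschetz pencils of a fixed degree are also symplectic invariants, and the arguments below do not decide this. Polarizations other than the canonical one are not treated.

Section \ref{sec:moduli} defines the count and section \ref{sec:cable} defines cables. Section \ref{sec:proof} deduces the two theorems from two lemmas, which are established in section \ref{sec:technical}. Section \ref{sec:example} applies the theorems to the quintic and to a Horikawa surface.

\section{Moduli spaces of embedded curves}\label{sec:moduli}

From now on $(X,J,\omega)$ is a compact K\"ahler surface with ample canonical bundle. Besides $\omega$, this section uses only that $K^2>0$ and that $X$, being a minimal surface of general type, contains no smoothly embedded sphere of square $-1$ \cite{FM}. All almost complex structures are tamed by $\omega$, and their space has the $C^\infty$ topology. For the standard theory of holomorphic curves, see \cite{MS,Tau96,Wen}.

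A \emph{symplectic surface} is a closed connected embedded surface on which $\omega$ is an area form. Two of them are called \emph{isotopic} if they are joined by a smooth family of symplectic surfaces.

\begin{Lemma}\label{lem:ham}
Isotopic symplectic surfaces are related by a Hamiltonian diffeomorphism.
\end{Lemma}

\begin{proof}
Parametrize the family $C_r$ so that its velocity $v_r$ is $\omega$-orthogonal to $C_r$. Then $\iota_{v_r}\omega$ vanishes on $TC_r$. Hence there is a smooth family of functions $H_r$ such that $H_r=0$ and $dH_r=\iota_{v_r}\omega$ along $C_r$. Its Hamiltonian flow takes $C_0$ to $C_r$.
\end{proof}

Let $J'$ be an almost complex structure. A \emph{$J'$-curve} is the image of a somewhere injective $J'$-holomorphic map from a closed connected Riemann surface. A \emph{$J'$-cycle} is a finite sum of distinct $J'$-curves, called its components, with positive integer coefficients. A cycle is called \emph{smooth} if it is one embedded curve with coefficient $1$.

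For $a\in H_2(X;\mathbb Z)$ put $d(a)=\frac12(a\cdot a-K\cdot a)$. A curve $C$ in the class $a$ whose domain has genus $g$ has index $\ind C=2(g-1-K\cdot a)$. The adjunction formula reads $a\cdot a+K\cdot a=2g-2+2\delta$, where $\delta\ge0$, with equality exactly when $C$ is embedded. Equivalently,
\begin{equation}\label{eq:adj}
d(a)=\tfrac12\ind C+\delta,\qquad a\cdot a=d(a)+g-1+\delta .
\end{equation}

Gromov compactness will be used in the following form. If $J_k\to J'$, a sequence of $J_k$-cycles of bounded area has a subsequence with constant homology class that converges to a $J'$-cycle in that class. The convergence holds for currents and, in the Hausdorff sense, for supports. No genus bound is needed, because the area bound leaves finitely many classes for the components, and adjunction then bounds their genera. If the cycles and their limit are all smooth, they have the same genus, so the limiting stable map has no further components and the convergence is $C^\infty$.

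Fix $n\ge1$, and let $P\subset X$ be a set of $d(nK)=\frac12n(n-1)K^2$ points. For $n=1$ this set is empty. Let $\mathcal M_n(J',P)$ be the set of smooth $J'$-cycles in the class $nK$ that contain $P$.

\begin{Definition}
The pair $(J',P)$ is called regular if every $J'$-curve $C$ satisfies
\begin{equation}\label{eq:gen}
\ind C\ge2\,\#(C\cap P),
\end{equation}
and if for each element of $\mathcal M_n(J',P)$ the normal deformation operator, restricted to the sections vanishing on $P$, is bijective.
\end{Definition}

For each $P$, a generic $J'$ is regular. A failure of \eqref{eq:gen} has codimension at least $2$. Therefore along a generic path between two regular pairs, \eqref{eq:gen} holds at all times, and the union of the sets $\mathcal M_n$ is a $1$-manifold whose boundary lies over the ends of the path. Its compactness comes from the following dimension count, which is that of \cite{Tau96}.

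\begin{Lemma}\label{lem:dim}
Let $Z$ be a cycle in a closed almost complex $4$-manifold that has no embedded sphere of square $-1$. Suppose that $Z$ contains a finite set $P$ and that its components satisfy \eqref{eq:gen}. Then $d([Z])\ge\#P$. If equality holds, $Z$ is connected, and $[Z]^2>0$, then $Z$ is smooth.
\end{Lemma}

\begin{proof}
Write $Z=\sum m_iC_i$ and $a_i=[C_i]$. By \eqref{eq:adj} one has $d(a_i)\ge\#(C_i\cap P)+\delta_i$. The second equation of \eqref{eq:adj} shows that $a_i^2<0$ would make $C_i$ an embedded sphere of square $-1$, so $a_i^2\ge0$. In the identity
$$
d([Z])=\sum_i m_i\,d(a_i)+\sum_i\binom{m_i}{2}a_i^2+\sum_{i<j}m_im_j\,a_i\cdot a_j,
$$
the first sum is at least $\#P+\sum\delta_i$ and all other terms are non-negative. In the case of equality the components are embedded and disjoint. If $Z$ is connected there is only one component, and if its square is positive its coefficient is $1$.
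\end{proof}

\begin{Definition}
For a regular pair $(J',P)$, let $\mathcal G_n(X,\omega)$ be the set of isotopy classes of symplectic surfaces that contain an odd number of elements of $\mathcal M_n(J',P)$.
\end{Definition}

\begin{Proposition}\label{prop:count}
The set $\mathcal G_n(X,\omega)$ is well defined and does not depend on $(J',P)$. A symplectomorphism $X_0\to X_1$ maps $\mathcal G_n(X_0,\omega_0)$ onto $\mathcal G_n(X_1,\omega_1)$.
\end{Proposition}

\begin{proof}
Along a generic path of pairs, a limit of elements of $\mathcal M_n$ is a connected cycle in the class $nK$ through $d(nK)$ points. It is smooth by lemma \ref{lem:dim}. So $\mathcal M_n$ is finite at the ends, and the $1$-manifold over the path is compact. The isotopy class of the curve is constant on each component of this manifold, and each component has an even number of boundary points. The last assertion holds because a symplectomorphism preserves $K$ and takes regular pairs to regular pairs.
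\end{proof}

\begin{Lemma}\label{lem:avoid}
Let $S\subset X$ be a Lagrangian sphere. Every class in $\mathcal G_n(X,\omega)$ contains a surface disjoint from $S$.
\end{Lemma}

\begin{proof}
Identify a neighborhood $N$ of $S$ with a disk cotangent bundle of the round sphere, and choose $P$ outside $N$. Collapsing the closed characteristics of $\partial N$ turns $X\setminus\operatorname{int}N$ into a closed symplectic manifold $X^+$ containing a symplectic sphere $\Sigma$ of square $-2$. Both $S$ and $\Sigma$ have normal Euler number $-2$, and an orientation-preserving diffeomorphism of $\mathbb{RP}^3$ is isotopic to the identity. So $X^+$ is diffeomorphic to $X$ as an oriented manifold, and has no sphere of square $-1$. Over $\mathbb Q$ there are isometries
$$
[S]^\perp\cong H_2(X\setminus N)\cong[\Sigma]^\perp ,
$$
which identify the canonical classes of $X$ and $X^+$.

Choose an almost complex structure on $X^+$ of the standard circle-invariant form near $\Sigma$, and generic elsewhere. A curve other than $\Sigma$ cannot stay in a tubular neighborhood of $\Sigma$, since it would meet $\Sigma$ negatively. Hence all curves other than $\Sigma$ satisfy \eqref{eq:gen}.

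Stretch the neck along $\partial N$, perturbing the resulting structures $J_k$ by amounts tending to zero so that they are regular. The given class contains a curve $C_k\in\mathcal M_n(J_k,P)$. By the compactness theorem for neck stretching \cite{LR,BEHWZ}, a subsequence converges to a connected building. Its outer level closes up to a cycle $Z$ in $X^+$ that contains $P$ and does not have $\Sigma$ as a component. The class of $Z$ is $nK-j[\Sigma]$ for some rational $j$, so $d([Z])=d(nK)-j^2$. Lemma \ref{lem:dim} gives $j=0$. Thus $Z$ is non-empty and disjoint from $\Sigma$. As the building is connected, it equals $Z$, and $C_k$ misses $S$ for large $k$.
\end{proof}

\section{Cables of symplectic surfaces}\label{sec:cable}

Let $C\subset X$ be a symplectic surface with $C\cdot C>0$, and let $m\ge2$. This section associates to $C$ an isotopy class of symplectic surfaces in the class $m[C]$.

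\begin{Definition}
A cabling datum for $C$ consists of a complex line bundle $L$ over a neighborhood of $C$, a section $\sigma$ of $L$, and a section $\tau$ of $L^m$, with the following properties.
\begin{enumerate}
\item The section $\sigma$ is transverse to zero, and its oriented zero set is $C$.
\item At each common zero $p$, the map $(d\sigma,d\tau):T_pX\to L_p\oplus L_p^m$ is an isomorphism, and the complex structure it induces on $T_pX$ is tamed by $\omega$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:cable}
Cabling data exist. For each of them and for all small $\lambda\in\mathbb C^*$, the equation $\sigma^m=\lambda\tau$ cuts out a symplectic surface near $C$. Its isotopy class depends only on $m$ and on the isotopy class of $C$.
\end{Lemma}

\begin{proof}
Let $\lambda_k\to0$, and let $x_k\to x\in C$ be solutions of $\sigma^m=\lambda_k\tau$. In a local trivialization, the differential of the equation at $x_k$ is
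$$
\xi_k=m\sigma^{m-1}d\sigma-\lambda_k\,d\tau .
$$
If $\tau(x)\neq0$, then $\xi_k/\sigma^{m-1}=m\,d\sigma-\sigma\,d\tau/\tau$ tends to $m\,d\sigma_x$. If $\tau(x)=0$, then after rescaling and passing to a subsequence $\xi_k$ tends to a non-zero complex combination of $d\sigma_x$ and $d\tau_x$. In both cases the limit is surjective and has symplectic kernel. So for small $\lambda$ the equation is transverse and its zero set is symplectic. The same argument applies uniformly to compact families of data. It remains to show that the data form a non-empty path-connected set.

Identify a neighborhood of $C$ with a neighborhood of the zero section in the symplectic normal bundle $\nu$. Call a datum \emph{split} if $L$ and $\tau$ are pulled back from $C$ and $\sigma$ is a real linear isomorphism $\ell:\nu\to L|_C$. For such triples the two conditions say that $\ell$ preserves orientation and that the zeros of $\tau|_C$ are nondegenerate and positive. Split data exist since $C\cdot C>0$. Their surfaces are cyclic covers of $C$ with at least one point of total ramification, so they are connected.

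Given any datum, identify $L$ with the pull-back of $L|_C$, and deform $\sigma$ linearly to its normal derivative $\ell$. Next replace $\tau(v)$ by $\tau(rv)$, with $r$ going from $1$ to $0$. To check the second condition at a zero $p$, identify $\nu_p$ with $\mathbb C$ through $\ell$, and write the restriction of $d\tau_p$ to $\nu_p$ as $v\mapsto b'v+b''\bar v$. At time $r$, the complex lines other than $T_pC$ are the kernels of $d\tau-c\,d\sigma$, $c\in\mathbb C$. They are graphs over $\nu_p$, on which $\omega$ equals
$$
\bigl(1+\kappa(|c-rb'|^2-r^2|b''|^2)\bigr)\,\omega|_{\nu_p}
$$
for a constant $\kappa>0$. Tameness thus means $\kappa r^2|b''|^2<1$, which persists as $r$ decreases. So every datum deforms to a split one. Since the positive complex structures on $\nu$ form a connected space, one can further assume that $L|_C=\nu$ with a fixed complex structure and that $\ell$ is the identity.

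Finally, let $\tau_0,\tau_1$ be sections of $\nu^m$ with nondegenerate positive zeros. By an isotopy of $C$ lifted to $\nu^m$, one can make them have the same zeros and agree near those zeros. Then $\tau_1=f\tau_0$ with $f:C\to\mathbb C^*$, and the two sections are joined by a path if $[f]\in H^1(C;\mathbb Z)$ is zero. Moving one zero around a loop $\gamma$ changes $[f]$ by the Poincar\'e dual of $\pm\gamma$. Indeed, the motion defines a section of a line bundle over $C\times S^1$, and its zero set is dual to the Chern class of that bundle. There is at least one zero, so $[f]$ can be made to vanish.

The construction commutes with symplectomorphisms. By lemma \ref{lem:ham}, the resulting class depends only on the isotopy class of $C$.
\end{proof}

This class is called the \emph{$m$-cable} of $C$. It has representatives in every neighborhood of $C$.

\section{Proof of theorems \ref{thm:main} and \ref{thm:sphere}}\label{sec:proof}

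The number $p_g=(b^+-1)/2$ is a topological invariant, and the cases $p_g=0$ and $p_g>0$ are handled separately. The isotopy class of a symplectic surface $D$ is written $\langle D\rangle$.

\begin{Lemma}\label{lem:pgzero}
If $p_g=0$ and $D$ is a smooth $m$-canonical curve, then $\mathcal G_m(X,\omega)=\{\langle D\rangle\}$.
\end{Lemma}

\begin{proof}
Here $m\ge2$, and $q=0$ because $\chi(\mathcal O_X)>0$. The curve $D$ is ample, hence connected. Put $d=d(mK)$. Kodaira vanishing and Riemann--Roch give $h^0(mK)=d+1$ and $h^1(mK)=0$. From the sequence $0\to\mathcal O_X\to mK\to N_D\to0$ one gets $h^0(N_D)=d$ and $h^1(N_D)=0$.

Choose a set $P$ of $d$ points on $D$ that impose independent conditions on $H^0(N_D)$. Then the constrained deformation operator of $D$ is bijective, and $D$ is the only member of $|mK|$ through $P$. Since $q=0$, it is the only $J$-cycle in its class through $P$. By compactness and the implicit function theorem, for regular $(J',P)$ with $J'$ close to $J$, the set $\mathcal M_m(J',P)$ consists of one curve, which is $C^1$-close to $D$.
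\end{proof}

\begin{Lemma}\label{lem:hodge}
There is a neighborhood $\mathcal N$ of $J$ with the following property. If $J'\in\mathcal N$, and $Z$ is a $J'$-cycle in the class $K$ that is not smooth, then every component of $Z$ has index at most $-2$.
\end{Lemma}

\begin{proof}
By compactness, for $J'$ close to $J$ every non-zero $J'$-cycle of area at most $\omega\cdot K$ is homologous to a non-zero effective divisor. If $Z$ is a single non-embedded curve with coefficient $1$, the claim follows from \eqref{eq:adj} and $d(K)=0$. Otherwise let $a$ be the class of a component. Both $a$ and $K-a$ are classes of non-zero effective divisors, so $0<K\cdot a<K^2$. The Hodge index theorem gives $a^2\le(K\cdot a)^2/K^2<K\cdot a$. Hence $d(a)<0$, and \eqref{eq:adj} applies again.
\end{proof}

\begin{Lemma}\label{lem:nonempty}
If $p_g>0$, then $\mathcal G_1(X,\omega)$ is not empty. If moreover $D$ is a smooth canonical curve, then $\mathcal G_1(X,\omega)=\{\langle D\rangle\}$.
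\end{Lemma}

\begin{proof}
By Taubes \cite{Tau00}, the Gromov invariant of the class $K$ is $\pm1$ on every closed symplectic $4$-manifold with $b^+>1$. This invariant is a weighted count of $J'$-cycles in the class $K$, for generic compatible $J'$, in which each smooth cycle has weight $\pm1$. For regular $J'\in\mathcal N$, all cycles in the class $K$ are smooth by lemma \ref{lem:hodge}. Their number is therefore odd, which proves the first claim.

The second claim follows from the argument of \cite[Lemma 3.2]{LP}. Let $\alpha$ be the real part of a holomorphic $2$-form with divisor $D$. It is closed, self-dual, and pointwise orthogonal to $\omega$. Let $J_\alpha$ be the orthogonal almost complex structure whose fundamental form is a positive multiple of $\omega+\alpha$. The self-dual part of the area element of a $J_\alpha$-complex line is a positive multiple of $\omega+\alpha$. So $\omega$ is positive on that line, and $\alpha$ is positive on it unless its base point is in $D$. Since $\int_D\alpha=0$, the only $J_\alpha$-cycle in the class $K$ is $D$. For regular $J'$ close to $J_\alpha$, all elements of $\mathcal M_1(J',\emptyset)$ are then $C^1$-close to $D$, hence isotopic to it.
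\end{proof}

To treat an arbitrary canonical system one needs an auxiliary pencil. The bundle $5K$ is very ample \cite{Bom}. Fix a Lefschetz pencil $\pi:X\dashrightarrow\mathbb{CP}^1$ in $|5K|$, and put $e=5K^2$. If a member were a sum $A+B$ of non-zero effective divisors, the Hodge index theorem would give
$$
A\cdot B\ge\frac{(K\cdot A)(K\cdot B)}{K^2}\ge\frac{5K^2-1}{K^2}\ge4,
$$
whereas a member has at most one node. So all members are irreducible. In particular, $\pi$ is non-constant on each component of each effective divisor homologous to $K$.

\begin{Definition}
An approximating sequence consists of an effective divisor $E$ homologous to $K$, an open set $U\supset\supp E$, almost complex structures $J_k\to J$ on $X$, and smooth $J_k$-cycles $C_k\to E$ in the class $K$, such that
\begin{enumerate}
\item each $J_k$ is integrable on $U$;
\item each $J_k$ equals $J$ near the base points of the pencil, and $\pi$ is $J_k$-holomorphic.
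\end{enumerate}
\end{Definition}

The proofs of the next two lemmas occupy section \ref{sec:technical}.

\begin{Lemma}\label{lem:approx}
Every class in $\mathcal G_1(X,\omega)$ contains all the curves $C_k$ of some approximating sequence.
\end{Lemma}

\begin{Lemma}\label{lem:standard}
Let $m\ge2$ be allowed, and let $D$ be a smooth $m$-canonical curve. Every approximating sequence has a subsequence along which the $m$-cable of $C_k$ is $\langle D\rangle$.
\end{Lemma}

\begin{proof}[Proof of theorems \ref{thm:main} and \ref{thm:sphere}]
Let $D\subset X$ be a smooth $m$-canonical curve with $m$ allowed. The lemmas above describe $\langle D\rangle$ in terms of $\omega$ alone. If $p_g=0$ or $m=1$, it is the only element of $\mathcal G_m(X,\omega)$. If $p_g>0$ and $m\ge2$, the set $\mathcal G_1(X,\omega)$ is non-empty, and $\langle D\rangle$ is the $m$-cable of each of its elements.

By proposition \ref{prop:count} and the naturality of cables, symplectomorphisms respect these descriptions. Thus $\varphi(D_0)$ is isotopic to $D_1$, and lemma \ref{lem:ham} gives theorem \ref{thm:main}.

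Let $S$ be a Lagrangian sphere. By lemma \ref{lem:avoid}, and because a cable of $C$ can be placed in any neighborhood of $C$, the class $\langle D\rangle$ contains a surface disjoint from $S$. By lemma \ref{lem:ham} this surface is $\psi(D)$ for a Hamiltonian diffeomorphism $\psi$. The sphere $\psi^{-1}(S)$ lies in $X\setminus D$, which gives theorem \ref{thm:sphere}.
\end{proof}

\section{Technical lemmas}\label{sec:technical}

A generic perturbation of $J$ is not integrable near the curves that it produces. The proof of lemma \ref{lem:approx} gets around this by letting the perturbation depend on the curve, a device familiar from constructions of virtual cycles.

\begin{proof}[Proof of lemma \ref{lem:approx}]
\emph{Step 1: boxes.} A \emph{box} is a closed bidisk $\{|x|\le1,\ |y|\le1\}$ in a holomorphic chart that avoids the base points, where $x$ is the composition of $\pi$ with a local coordinate on $\mathbb{CP}^1$. A cycle is \emph{adapted} to a finite collection of boxes if it misses the set $\{1/2\le|y|\le1\}$ of each box, and each of its components has positive intersection number with the disk $\{x=0\}$ of some box.

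Suppose that $J_k\to J$ and that $J_k$-cycles $Z_k$ converge to an adapted divisor $E$. Then $Z_k$ is adapted for large $k$. The first condition follows from Hausdorff convergence. The second holds because any sequence of components of the $Z_k$ subconverges to a non-zero effective divisor supported on $E$.

Let $\mathcal E$ be the set of effective divisors homologous to $K$. It is compact in the topology of currents. Each $E\in\mathcal E$ is adapted to some collection: take one box at a general point of each component, in which $\supp E=\{y=0\}$. A neighborhood of $E$ in $\mathcal E$ is adapted to the same collection, and it contains a neighborhood defined by finitely many integrals. By compactness there are smooth $2$-forms $\beta_1,\dots,\beta_N$, finitely many collections $\mathcal Q_a$, and smooth functions $\chi_a:\mathbb R^N\to[0,1]$ with the following properties, where $I(Z)=(\int_Z\beta_1,\dots,\int_Z\beta_N)$:
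\begin{enumerate}
\item for each $E\in\mathcal E$, some $\chi_a(I(E))$ is positive;
\item if $E\in\mathcal E$ and $I(E)\in\supp\chi_a$, then $E$ is adapted to $\mathcal Q_a$.
\end{enumerate}
By compactness and the previous paragraph, after shrinking $\mathcal N$ both properties hold for all $J'$-cycles in the class $K$ with $J'\in\mathcal N$. Take $\mathcal N$ to be contractible.

\emph{Step 2: perturbations.} Fix a cutoff function $\theta$ equal to $1$ on $[0,1/2]$ and to $0$ near $1$. In a box, consider the real endomorphisms of $TX$ of the form
$$
\mu=v\,d\bar x\otimes\partial_y+\bar v\,dx\otimes\partial_{\bar y},\qquad v=\theta(|y|)\sum_{j=0}^{e-1}v_j(x)\,y^j,
$$
where the $v_j$ are smooth and supported in $\{|x|\le1/2\}$. Let $\mathcal V_a$ be the space of sums of such tensors over the boxes of $\mathcal Q_a$. As usual, one works in a dense separable Banach subspace given by a Floer norm.

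Any sum $\mu$ of such tensors anticommutes with $J$, takes values in $\ker d\pi$, and vanishes on $\ker d\pi$. Thus $J+\mu$ is an almost complex structure for which $\pi$ is holomorphic. Its $(0,1)$-vectors are locally spanned by $\partial_{\bar y}$ and $\partial_{\bar x}+\frac i2v\,\partial_y$, where $v$ is the coefficient of $\mu$. It is therefore integrable wherever $\mu$ is holomorphic along the fibers of $\pi$. This holds outside the sets $\{1/2\le|y|\le1\}$ of the boxes involved.

For small $\boldsymbol\mu=(\mu_a)\in\prod\mathcal V_a$ and $z\in\mathbb R^N$ put
$$
J_{\boldsymbol\mu,z}=J+\sum_a\chi_a(z)\mu_a\in\mathcal N .
$$
A \emph{$\boldsymbol\mu$-solution} is a cycle $Z$ in the class $K$ that is holomorphic for $J_{\boldsymbol\mu,I(Z)}$.

\emph{Step 3: for generic small $\boldsymbol\mu$, all solutions are smooth.} Fix the genera, classes and coefficients of the components, and regard a solution $Z$ as a tuple of somewhere injective maps $u_i$ with distinct images. Let $\mathbf D$ be the sum of their usual linearized operators, including the variations of the domains. The linearized equation in the variables $(\xi,\dot{\boldsymbol\mu})$ is
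\begin{equation}\label{eq:lin}
\mathbf D\xi+\mathbf B\Bigl(\sum_a\chi_a\,\dot\mu_a+\sum_a d\chi_a(dI(\xi))\,\mu_a\Bigr),
\end{equation}
where $\mathbf B$ is the derivative of the Cauchy--Riemann operators with respect to the almost complex structure.

Choose $a$ with $\chi_a(I(Z))>0$. Then the image of $\mathbf D$ and $\mathbf B(\mathcal V_a)$ together span the target. To see this, let $\eta=(\eta_i)$ annihilate both. Because the domains vary, $\eta_i$ annihilates the tangent directions of $u_i$. The cycle $Z$ is adapted to $\mathcal Q_a$. So in each box, over a small general disk in $\{|x|<1/2\}$, its support is a union of disjoint graphs $y=y_1(x),\dots,y_l(x)$. Here $l\le e$, by positivity of intersections with a member of the pencil. Let $h_1(x),\dots,h_l(x)$ be the $\partial_y$-components of $\eta$ on these graphs. Since the $v_j$ are arbitrary,
$$
h_1y_1^j+\dots+h_ly_l^j=0\qquad(0\le j<e).
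$$
By Vandermonde's determinant, all of $h_1,\dots,h_l$ vanish. Every component of $Z$ contains one of the graphs in some box. So each $\eta_i$ vanishes on an open set, and $\eta=0$ by unique continuation.

It follows that \eqref{eq:lin} is surjective. Indeed, the term of the last sum with index $b$ can be absorbed into $\dot\mu_b$ if $\chi_b>0$, and it is zero if $\chi_b=0$, because $\chi_b$ then has a minimum. For fixed $\boldsymbol\mu$, the operator \eqref{eq:lin} differs from $\mathbf D$ by an operator of finite rank. By the Sard--Smale theorem, for generic small $\boldsymbol\mu$ the solutions of each type form a manifold of dimension $\sum\ind u_i$. By lemma \ref{lem:hodge}, this is negative unless $Z$ is smooth.

\emph{Step 4: each $\mathfrak c\in\mathcal G_1(X,\omega)$ contains a solution.} Let $\boldsymbol\mu$ be as in step 3, and let $J'\in\mathcal N$ be regular. Choose a smooth family $J_{r,z}\in\mathcal N$, for $r\in[0,1]$, with $J_{0,z}=J_{\boldsymbol\mu,z}$ and $J_{1,z}=J'$. Only a bounded set of $z$ matters. Consider the pairs $(r,Z)$ in which $Z$ is a $J_{r,I(Z)}$-cycle in the class $K$.

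For $0<r<1$ the almost complex structure can be varied anywhere on $X$. An element of the cokernel of the universal linearization then vanishes at all injective points, so it is zero. Hence these pairs are cut out transversely for a generic family. The non-smooth types have dimension at most $-1$ and do not occur. They do not occur at $r=0$ or $r=1$ either. So the pairs form a compact space of smooth cycles. If none of those with $Z\in\mathfrak c$ had $r=0$, they would form a compact $1$-manifold with boundary $\mathfrak c\cap\mathcal M_1(J',\emptyset)$. This set has an odd number of elements, a contradiction.

\emph{Step 5.} Take generic $\boldsymbol\mu_k\to0$ and $\boldsymbol\mu_k$-solutions $C_k\in\mathfrak c$, and put $J_k=J_{\boldsymbol\mu_k,I(C_k)}$. Along a subsequence, $C_k$ converges to some $E\in\mathcal E$. If $I(E)\notin\supp\chi_a$, then $\chi_a(I(C_k))=0$ for large $k$. For the remaining $a$, the divisor $E$ is adapted to $\mathcal Q_a$. Let $U$ be the complement of the sets $\{1/2\le|y|\le1\}$ of the boxes in these collections. It contains $\supp E$, and $J_k$ is integrable on it for large $k$.
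\end{proof}

The proof of lemma \ref{lem:standard} needs a uniform solution of the $\bar\partial$-equation. Write $\partial_k$ and $\bar\partial_k$ for the operators of $J_k$.

\begin{Lemma}\label{lem:dbar}
Let $J_k\to J$ be integrable on an open set $U'$. Let $\rho$ be a smooth strictly $J$-plurisubharmonic function on $U'$ such that $\Omega=\{\rho<0\}$ has compact closure in $U'$. Let $\gamma_k$ be $\bar\partial_k$-closed $(0,1)$-forms on $U'$ that tend to $0$ in $C^\infty_{\rm loc}$. Then for large $k$ there are functions $w_k$ on $\Omega$ with $\bar\partial_kw_k=\gamma_k$ and $w_k\to0$ in $C^\infty_{\rm loc}(\Omega)$.
\end{Lemma}

\begin{proof}
For large $k$, the forms $\kappa_k=i\partial_k\bar\partial_k\rho$ are K\"ahler near $\overline\Omega$, and they converge smoothly. The function $-1/\rho$ is a plurisubharmonic exhaustion of $(\Omega,J_k)$. Choose $b$, independent of $k$, with $b\kappa_k+\operatorname{Ric}(\kappa_k)\ge\kappa_k$. H\"ormander's estimate \cite[Theorem VIII.6.5]{Dem} gives solutions with $\int_\Omega|w_k|^2e^{-b\rho}\le\int_\Omega|\gamma_k|^2e^{-b\rho}$. Interior elliptic estimates finish the proof.
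\end{proof}

Applying this on a small ball to $\bar\partial_k$ of the coordinate functions, one sees that $J$-holomorphic coordinates in $U$ are locally smooth limits of $J_k$-holomorphic coordinates. Below, local statements about $C_k$ refer to such converging coordinates.

\begin{proof}[Proof of lemma \ref{lem:standard}]
Let $L=\mathcal O(E)$, and let $s$ be a section with divisor $E$. The plan is to approximate an algebraic pencil $s^m=\lambda t$ by a family $\sigma_k^m=\lambda\tau_k$ that runs from the cable of $C_k$ to $\{t=0\}$. It will be holomorphic near $E$, except close to the zeros of $t$.

\emph{Step 1: the sheets of $C_k$.} The maps $\pi:C_k\to\mathbb{CP}^1$ are holomorphic, non-constant for large $k$, and of degree at most $e$. The genus of $C_k$ is fixed, so the number of their critical values is bounded. Pass to a subsequence along which the critical values converge to a finite set. Let $\Lambda$ consist of the points of $\supp E$ that lie over this set, the singular points of $\supp E$, the base points on it, and the critical points of $\pi|_{\supp E}$. It is finite.

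A point $p\in\supp E\setminus\Lambda$ is the center of a box in which $\supp E=\{y=0\}$ and, for large $k$, the curve $C_k$ is a disjoint union of holomorphic graphs $y=y_i(x)$, $1\le i\le l\le e$. The functions $y_i$ depend on $k$ and tend to $0$. The key estimate is that there is a constant $c$, independent of $k$, such that
\begin{equation}\label{eq:sheets}
|y_i'-y_j'|\le c\,|y_i-y_j|\qquad\text{for }|x|\le1/4 .
\end{equation}

To prove it, let $Y_k$ be the normalization of the union of the non-diagonal components of $C_k\times_{\mathbb{CP}^1}C_k$. This is a closed Riemann surface, possibly disconnected, with a $J_k$-holomorphic map to $X\times X$ of bounded area.

Cover $\supp E\times\supp E$ by finitely many open sets $O'_\alpha\Subset O_\alpha\Subset U\times U$ of two kinds. Either the closure of $O_\alpha$ misses the diagonal, and one puts $g_{\alpha,k}=0$. Or $O_\alpha$ is the product of a small ball with itself, and one puts $g_{\alpha,k}(q,q')=\log|z_k(q)-z_k(q')|$ for converging $J_k$-holomorphic coordinates $z_k$. These functions are plurisubharmonic, and on overlaps they differ by at most a constant $M$ independent of $k$. Choose smooth functions $\phi_\alpha$ equal to $0$ on $O'_\alpha$ and to $-M-1$ outside a compact subset of $O_\alpha$. On $\bigcup O'_\alpha$ form
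$$
\max_\alpha\,(g_{\alpha,k}+\phi_\alpha),
$$
the maximum being over the terms defined at the given point. The term with index $\alpha$ plays no role near $\partial O_\alpha$. Let $u_k$ be the pull-back of this function to $Y_k$. It is locally Lipschitz away from finitely many logarithmic poles. The measure $\Delta u_k$ is bounded below by a fixed negative multiple of the pulled-back area form, so its negative part has mass at most a constant $c_1$. For $a<b$, the truncation $v=\min(\max(u_k,a),b)-a$ therefore satisfies
\begin{equation}\label{eq:energy}
\int_{Y_k}|\nabla v|^2=-\int_{Y_k}v\,\Delta u_k\le c_1(b-a).
\end{equation}

Two distinct sheets embed the disk $\{|x|<1\}$ conformally in $Y_k$. On it, $u_k$ differs by at most a constant $c_2$ from the harmonic function $h=\log|y_i-y_j|$. Put $a=\min h+c_2$ and $b=\max h-c_2$, with the extrema taken over $|x|\le1/2$, and suppose $a<b$. By the maximum principle, $v$ takes both values $0$ and $b-a$ on every circle $|x|=r$ with $1/2\le r<1$. Hence
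$$
\int_{Y_k}|\nabla v|^2\ge\frac{\log2}{2\pi}\,(b-a)^2 .
$$
Together with \eqref{eq:energy}, this bounds $b-a$. So the oscillation of $h$ on $|x|\le1/2$ is bounded independently of $k$, and the gradient estimate for harmonic functions gives \eqref{eq:sheets}.

\emph{Step 2: the algebraic pencil.} Reider's theorem \cite{Rei} states that if $H$ is nef, $H^2\ge5$, and $|K+H|$ has a base point, then there is a non-zero effective divisor $G$ with $(H\cdot G,G^2)$ equal to $(0,-1)$ or $(1,0)$. Take $H=mE-K$, which is numerically $(m-1)K$. The first alternative is excluded by ampleness. The second forces $K\cdot G=1$ and $G^2=0$, which contradicts the evenness of $K\cdot G+G^2$. So $L^m$ is base point free.

By Bertini's theorem there is $t\in H^0(L^m)$ whose divisor $T$ is smooth, misses $\Lambda$, and is transverse to $\supp E$. The curve $T$ is isotopic to $D$. Indeed, $L^m$ differs from $mK$ by an element of $\Pic^0(X)$. By Kodaira vanishing, the linear systems $|mK+\eta|$ with $\eta\in\Pic^0(X)$ form a projective bundle over $\Pic^0(X)$, and the smooth members form a Zariski open, hence connected, subset of it.

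Put $F=s^m/t$, and let $R\subset\mathbb C^*$ be the finite set of critical values of $F$ on $X\setminus(\supp E\cup T)$.

\emph{Step 3: an equation for $C_k$.} Near each point of $\supp E$, choose a bidisk in which $\supp E$ is proper over the first coordinate. Let $f_{\alpha,k}$ be the Weierstrass polynomial of $C_k$ there. Its coefficients are bounded and $C_k\to E$ as currents, so it converges to the Weierstrass polynomial $f_\alpha$ of $E$. Take finitely many of these bidisks, and complete them to a cover of $X$ by an open set whose closure misses $\supp E$, on which $f_{\alpha,k}=f_\alpha=1$.

The quotients $f_{\alpha,k}/f_{\beta,k}$ are $J_k$-holomorphic and nowhere zero. They converge to $f_\alpha/f_\beta$ away from $\supp E$, and hence everywhere by Cauchy's formula. Write $s=f_\alpha\epsilon_\alpha$, take a partition of unity $\theta_\alpha$, and put
$$
\sigma_k=\sum_\alpha\theta_\alpha f_{\alpha,k}\,\epsilon_\alpha .
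$$
Then $\sigma_k\to s$ smoothly. Locally, $\sigma_k$ is the product of $f_{\alpha,k}$ with a section that converges smoothly to $\epsilon_\alpha$. For large $k$ it therefore vanishes transversely and exactly along $C_k$.

\emph{Step 4: the points of $T\cap\supp E$.} Let $p$ be such a point, and use the box of step 1. There $\sigma_k=\prod(y-y_i)\cdot\epsilon_k$, with $\epsilon_k$ converging smoothly to a nowhere zero holomorphic section $\epsilon$. The function $\tilde t=t/\epsilon^m$ satisfies $\tilde t(p)=0$ and $\partial_x\tilde t(p)\ne0$. Choose an open neighborhood $W_p$ of $p$, relatively compact in $\{|x|<1/4,\ |y|<1\}$, on whose closure
\begin{equation}\label{eq:W}
2mec\,|\tilde t|<|\partial_x\tilde t| .
\end{equation}
Let $W$ be the union of the $W_p$.

Let $\tau_k$ be any sections of the form $t\cdot(\text{function})$, where the functions tend smoothly to $1$. Put
$$
F_k=\sigma_k^m/\tau_k,\qquad Z_{k,\lambda}=\{\sigma_k^m=\lambda\tau_k\},\qquad Z_{k,\infty}=T .
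$$
One claims that for large $k$ and all $\lambda\in\mathbb C^*\cup\{\infty\}$, the set $Z_{k,\lambda}$ is cut out transversely and is symplectic inside $W$.

At a point of $T$ the tangent plane of $Z_{k,\lambda}$ is that of $T$, since $m\ge2$. At a point $(x,y)\in W_p$ outside $C_k\cup T$, number the sheets so that $y_1(x)$ is nearest to $y$, and put $\tilde t_k=\tau_k/\epsilon_k^m$. Then
\begin{equation}\label{eq:dlog}
\tilde t_k\,d\log F_k=mA\,\tilde t_k\,(dy-y_1'\,dx)-mB\,\tilde t_k\,dx-d\tilde t_k,
\end{equation}
where
$$
A=\sum_i\frac1{y-y_i},\qquad B=\sum_i\frac{y_i'-y_1'}{y-y_i}.
$$
As $|y_i-y_1|\le2|y-y_i|$, the estimate \eqref{eq:sheets} gives $|B|\le2ec$. The $(0,1)$-part of \eqref{eq:dlog} is $-\bar\partial_k\tilde t_k$, which tends to $0$ uniformly. Evaluate the $(1,0)$-part on $\partial_x+y_1'\partial_y$. The term containing $A$ drops out, and what remains has absolute value at least
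$$
|\partial_x\tilde t|-2mec\,|\tilde t|-o(1).
$$
By \eqref{eq:W} this is bounded away from zero. So $dF_k$ is surjective and its kernel is uniformly close to a $J$-complex line, which proves the claim.

For large $k$ the set $C_k\cap T$ lies in $W$. At its points $d\sigma_k$ is a non-zero complex multiple of some $dy-y_i'\,dx$, and the pair $(dy-y_i'\,dx,\,d\tilde t_k)$ is close to the $J$-linear isomorphism $(dy,d\tilde t)$. Thus $(L,\sigma_k,\tau_k)$ is a cabling datum for $C_k$.

\emph{Step 5: the choice of $\tau_k$.} By step 3, the form $\gamma_k=\bar\partial_k\log(\sigma_k^m/t)$ extends smoothly across $C_k$ to a $\bar\partial_k$-closed form on $U\setminus T$, and it tends to $0$ in $C^\infty_{\rm loc}$.

The divisor $T$ is ample, so $X\setminus T$ has a smooth strictly plurisubharmonic exhaustion $\rho_0$. Subtract a constant so that $\rho_0<0$ on the compact set $\supp E\setminus W$. For a large constant $M'$, the function $\rho=\rho_0+M'|F|^2$ defines a domain $\Omega=\{\rho<0\}$ that contains $\supp E\setminus W$ and has compact closure in $U\setminus T$. Let $w_k$ be given by lemma \ref{lem:dbar}. Choose a cutoff function $\zeta$ supported in $\Omega$ and equal to $1$ on an open set $V\supset\supp E\setminus W$, and put
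$$
\tau_k=t\cdot\exp(\zeta w_k).
$$
Step 4 applies to these sections, and $F_k$ is $J_k$-holomorphic on $V$.

\emph{Step 6: the isotopy.} Call $\lambda\in\mathbb C^*\cup\{\infty\}$ \emph{good} for $k$ if $Z_{k,\lambda}$ is cut out transversely and is symplectic. This is an open condition. Let $R'\subset\mathbb C^*$ be a union of small disjoint closed disks centered at the points of $R$.

The compact set $X\setminus(V\cup W)$ misses $\supp E$. On it, $1/F_k$ converges in $C^1$ to the holomorphic function $1/F$, whose differential vanishes only where $F\in R$. So for large $k$, and for all $\lambda\notin R'$, the two conditions hold on this set. They hold on $W$ by step 4. They hold on $V$ unless $\lambda$ is one of the countably many critical values of the holomorphic function $F_k|_V$.

Fix such a $k$. All points of the connected surface $(\mathbb C^*\cup\{\infty\})\setminus R'$ outside a countable set are good. Hence there is a smooth path of good values from an arbitrarily small $\lambda$ to $\infty$. The surfaces $Z_{k,\lambda}$ along this path form an isotopy from the $m$-cable of $C_k$ to $T$, and $T$ is isotopic to $D$ by step 2.
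\end{proof}

\section{Two examples}\label{sec:example}

Let $X\subset\mathbb{CP}^3$ be the Fermat quintic with the Fubini--Study form. Its canonical bundle is $\mathcal O(1)$ and $K^2=5$, so every degree is allowed. The complement of a coordinate hyperplane section is the Milnor fiber
$$
M=\{z_1^5+z_2^5+z_3^5+1=0\}\subset\mathbb C^3 .
$$
The case $m=1$ of theorems \ref{thm:main} and \ref{thm:sphere} takes the following form.

\begin{Proposition}
Every symplectomorphism of the quintic surface is Hamiltonian isotopic to one that preserves $M$. Every Lagrangian sphere in the quintic is Hamiltonian isotopic to one in $M$. \qed
\end{Proposition}

The theorems also apply to spheres and maps that do not come from algebraic monodromy. Let $X$ be the double cover of $\mathbb{CP}^1\times\mathbb{CP}^1$ branched along a smooth curve of bidegree $(6,12)$, with a K\"ahler form in the class $K$. Its canonical bundle is the pull-back of $\mathcal O(1,4)$, so it is ample and has a smooth member $D$. The algebraic vanishing cycles are orthogonal to the rank two lattice pulled back from the quadric \cite{Aur06}. In contrast, Akhmedov, Auroux and Katzarkov \cite{AAK} represent every class of square $-2$ in $K^\perp$ by a Lagrangian sphere. By theorem \ref{thm:sphere}, each of these classes is represented by a Lagrangian sphere in the single affine surface $X\setminus D$.

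\end{document}
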